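\documentclass[oneside]{amsart}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
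\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Avg}{Avg}

\title[Leopoldt's conjecture in odd degree]{Leopoldt's conjecture at 2 for a positive proportion of number fields of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Leopoldt's conjecture at the prime $2$ holds for a positive proportion of the number fields of any given odd degree and signature, including the totally real one, when fields are ordered by the height of a defining polynomial. Over all signatures, the proportion tends to $1$ exponentially fast with the degree. We obtain similar results for the conjectures of Iwasawa, Gross--Kuz'min and Greenberg.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field with $r_1$ real and $r_2$ complex places, and let $p$ be a prime. The number of independent $\Z_p$-extensions of $K$ is $r_2+1+\delta_p(K)$, where the \textit{Leopoldt defect} $\delta_p(K)$ is the $\Z_p$-rank of the kernel of the natural map
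\begin{align*}
\mathcal{O}_K^\times\otimes\Z_p\rightarrow \prod_{v\mid p}\varprojlim_m \mathcal{O}_{K_v}^\times/\mathcal{O}_{K_v}^{\times p^m};
\end{align*}
see \cite[Theorem 13.4]{Was}. \textit{Leopoldt's conjecture} states that $\delta_p(K)=0$. Transcendence methods prove it for abelian extensions of $\Q$ and of imaginary quadratic fields \cite{Ax,Bru}, and for certain other Galois groups \cite{EKW}. For a general field, they show only that the defect is at most half the unit rank \cite{Wal}. The conjecture has also been verified in some parametrised families of small degree whose units are known explicitly \cite{BS,FJ}. None of these results reaches a typical field, which has Galois group $S_n$ and no evident units. In this paper we ask whether the conjecture holds for a positive proportion of the fields of a given degree and signature, and we answer this question for $p=2$ in every odd degree.

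Some information can be read off from known results on class groups. A field with a single prime above $2$ and odd narrow class number satisfies Leopoldt's conjecture at $2$ (see \cite{GJ}). Ho--Shankar--Varma \cite{HSV}, extending the cubic case \cite{BV}, bound the average size of the $2$-torsion of the narrow class group by $1+2^{-r_2}$ for fields defined by binary forms of odd degree. This argument has two limitations. Firstly, as the degree grows, almost all fields have several primes above $2$. Secondly, for totally real fields the bound is $2$, which is consistent with every narrow class number being even. The totally real case is of particular interest, since there the conjecture is equivalent to the $p$-adic zeta function having a pole at $s=1$ \cite{Col}. We know of no published positive proportion result in this case, even for cubic fields.

For the rest of the paper, fix an odd integer $n=2g+1\geq 3$ and write $\delta(K)\coloneqq\delta_2(K)$. Let $\cF$ be the set of irreducible polynomials
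\begin{align*}
f=x^n+c_2x^{n-2}+c_3x^{n-3}+\cdots+c_n\in\Z[x],
\end{align*}
ordered by the height $\hgt(f)\coloneqq\max_k|c_k|^{1/k}$. Put $K_f\coloneqq\Q[x]/(f)$, and let $\theta$ be the class of $x$. Every number field of degree $n$ is some $K_f$, and the polynomials with Galois group $S_n$ have density $1$. Denote by $\cF_{r_2}\subseteq\cF$ the subset on which $K_f$ has $r_2$ complex places, and by $\cF'_{r_2}\subseteq\cF_{r_2}$ the subset, of positive density, on which the index of $\Z[\theta]$ in the ring of integers is a power of $2$.

\begin{introtheorem}[Theorem \ref{mainthm}, Corollary \ref{mostcor}, Theorem \ref{realthm}]\label{ThmA}
Let $n=2g+1\geq 3$ and $0\leq r_2\leq g$.
\begin{itemize}
\item[(1)] Leopoldt's conjecture at $2$ holds for $K_f$ for a set of $f$ of positive lower density in $\cF_{r_2}$. In particular, it holds for a positive proportion of totally real fields of degree $n$.
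\item[(2)] For each $k\geq 1$, the set of $f$ with $\delta(K_f)\geq k$ has upper density in $\cF_{r_2}$ at most
\begin{align*}
\frac{1}{2^k-1}\Big(\frac{\pi^2}{8}\,2^{-r_2}+2^{-g}\Big).
\end{align*}
\item[(3)] The set of $f$ for which Leopoldt's conjecture at $2$ fails has upper density $O(e^{-cn})$ in $\cF$, where $c>0$ and the implied constant are absolute.
\end{itemize}
\end{introtheorem}

To bound the defect, we reduce the $\Z_2$-module of additive characters of $G_{K_f}$ modulo $2$. The result lies in a Selmer group for $J[2]$, where $J$ is the Jacobian of $y^2=f(x)$. (Reductions of this kind, for tensor constructions on $J[2]$, are used by Dogra \cite{Dog} and Berry \cite{Ber} to bound Bloch--Kato Selmer groups.) We then bound the average size of our Selmer group with the orbit counts of Bhargava--Gross \cite{BG}. On a sufficiently small $2$-adic congruence class in $\cF'_{r_2}$, the outcome is
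\begin{align}\label{introavg}
\Avg\, 2^{\delta(K_f)}\leq 1+2^{-r_2}+2^{-g}\beta,
\end{align}
where $\beta$ is a normalised Gauss sum over the roots of unity in $K_f\otimes\Q_2$. When there is one prime above $2$ we have $\beta=1$, and the last term is the excess found by Bhargava--Hanke--Shankar \cite{BHS} and Siad \cite{Sia} in the class groups of monogenic fields. Our main observation is that $\beta$ can be \textit{negative} when there are three primes above $2$. The right-hand side of \eqref{introavg} is then less than $2$, even if $r_2=0$.

The same count applies to the cyclotomic $\Z_2$-extension $K_\infty$ of $K$. Let $X(K)$ be the Galois group of the maximal abelian pro-$2$ extension of $K_\infty$ unramified at all places, including the real ones, and let $X'(K)$ be its largest quotient in which the primes above $2$ split completely. Iwasawa's conjecture states that the $\mu$-invariant of $X(K)$ vanishes. The Gross--Kuz'min conjecture states that the $\mathrm{Gal}(K_\infty/K)$-coinvariants of $X'(K)$ are finite. Greenberg's conjecture \cite{Gre} states that $X(K)$ is finite if $K$ is totally real.

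\begin{introtheorem}[Theorem \ref{iwasawathm}]\label{ThmB}
The conjectures of Iwasawa and Gross--Kuz'min at $2$ hold for $K_f$ for a set of $f$ of lower density at least $1-2^{2-r_1-r_2}$ in $\cF'_{r_2}$. Greenberg's conjecture at $2$ holds for a set of lower density at least $1-(n+1)2^{1-n}$ in $\cF'_0$.
\end{introtheorem}

Both theorems are unconditional. They do not prove any of these conjectures for all fields, and they say nothing about odd primes, even degrees, or the ordering by discriminant.

\subsection{Notation and conventions}

For a ring $R$, let $\cP(R)\simeq R^{n-1}$ be the set of monic polynomials of degree $n$ over $R$ with no $x^{n-1}$ term. We give $\cP(\R)$ the Lebesgue measure and $\cP(\Z_p)$ the Haar measure of mass $1$. Densities are taken with respect to $\hgt$. For a function $u$ on a set $\cC\subseteq\cF$, we denote by $\Avg_{\cC}u$ the limit superior, as $X\to\infty$, of the mean of $u$ over $\{f\in\cC:\hgt(f)<X\}$.

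Let $k$ be a field of characteristic $0$, let $f\in k[x]$ be monic and separable of degree $n$, and let $L=k[x]/(f)$. We define
\begin{align*}
H_k\coloneqq\ker\big(\Nm:L^\times/L^{\times2}\rightarrow k^\times/k^{\times2}\big),
\end{align*}
omitting $f$ from the notation. Since $n$ is odd, we have $L^\times/L^{\times2}=k^\times/k^{\times2}\oplus H_k$. Moreover, $H_k\simeq H^1(k,J[2])$ by \cite{Sch}.

For $k=\Q_p$, we write $H_p$ for $H_k$ and $L=\prod_vL_v$ for the decomposition into fields. The number of factors is denoted by $s_p$. The product of the Hilbert symbols of the $L_v$ is denoted by $\langle\ ,\ \rangle$. We have $\langle c,\alpha\rangle=(c,\Nm\alpha)_{\Q_p}$ for $c\in\Q_p^\times$, so the above direct sum is orthogonal and $\langle\ ,\ \rangle$ is non-degenerate on $H_p$. Orthogonal complements are always taken inside $H_p$. The diagonal quadratic form with coefficients $a_1,\dots,a_m$ is written $[a_1,\dots,a_m]$.

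\section{Explicit descent and the Leopoldt defect}

For $\alpha\in H_k$, define a symmetric bilinear form on $L$ by
\begin{align*}
B_\alpha(y,z)\coloneqq\Tr_{L/k}\big(\alpha yz/f'(\theta)\big).
\end{align*}
By Euler's formula, $B_1(y,z)$ is the coefficient of $\theta^{n-1}$ in $yz$. Hence $B_1$ is the sum of $g$ hyperbolic planes and $[1]$. As $\Nm\alpha$ is a square, $B_\alpha$ and $B_1$ have the same determinant modulo squares.

For $\alpha\in H_p$, let $e_p(\alpha)\in\{\pm1\}$ be the ratio of the Hasse invariants of $B_\alpha$ and $B_1$. Thus $e_p(\alpha)=1$ if and only if $B_\alpha\simeq B_1$. The next lemma says that $e_p$ is a quadratic form; compare \cite{PR}.

\begin{lemma}\label{quadlemma}
For $\alpha,\alpha'\in H_p$, we have $e_p(\alpha\alpha')=e_p(\alpha)e_p(\alpha')\langle\alpha,\alpha'\rangle$.
\end{lemma}
\begin{proof}
Fix a non-trivial additive character $\psi$ of $\Q_p$, and let $\gamma$ be the associated Weil index \cite{Wei}. For two forms of the same rank and determinant, the ratio of the Weil indices is the ratio of the Hasse invariants. Let $\gamma_v$ be the Weil index over $L_v$ for the character $y\mapsto\psi(\Tr(y/f'(\theta)))$. The index of a form $Q$ depends only on the function $\psi\circ Q$, and is multiplicative in orthogonal sums. Therefore
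\begin{align*}
e_p(\alpha)=\gamma(B_\alpha)/\gamma(B_1)=\prod_v\gamma_v([\alpha_v])/\gamma_v([1]).
\end{align*}
The lemma now follows from Weil's identity $\gamma_v([ab])\gamma_v([1])=\gamma_v([a])\gamma_v([b])(a,b)_{L_v}$.
\end{proof}

\subsection{Local conditions}

Let $p$ be odd and let $f\in\cP(\Z_p)$ be separable. Denote by $U_p\subseteq H_p$ the subgroup of classes whose valuation is even in each $L_v$. The unit classes of $L$ form a group of order $2^{s_p}$, and the norm maps this group onto $\Z_p^\times/\Z_p^{\times2}$ because $n$ is odd. Hence $\#U_p=2^{s_p-1}$. The pairing is trivial on $U_p$, so $e_p$ restricts to a character of $U_p$ by Lemma \ref{quadlemma}. We denote its kernel by $U_p^+$.

We call $f$ \textit{maximal at $p$} if $\Z_p[\theta]$ is the maximal order of $L$. In that case, each class in $U_p$ is represented by a unit $\alpha$ of $\Z_p[\theta]$. The form $B_\alpha$ is then unimodular on $\Z_p[\theta]$, and so $U_p^+=U_p$. For $f\in\cF$, we may therefore define the finite number
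\begin{align*}
t(f)\coloneqq\#\{p\text{ odd}:U_p^+\neq U_p\}.
\end{align*}

Now let $p=2$. Denote by $M\subseteq H_2$ the image of the roots of unity of norm $1$ in $L$. The roots of unity in each $L_v$ have an image of order $2$ in $L_v^\times/L_v^{\times2}$, their norms are $\pm1$, and $\Nm_{L/\Q_2}(-1)=-1$. Hence $\#M=2^{s_2-1}$. The Gauss sum of the introduction is
\begin{align*}
\beta(f)\coloneqq\frac{1}{\#M}\sum_{\zeta\in M}e_2(\zeta).
\end{align*}

\begin{lemma}\label{gausslemma}
We have
\begin{align*}
\#\{\alpha\in M^\perp:e_2(\alpha)=1\}=2^{2g+s_2-2}\big(1+2^{-g}\beta(f)\big).
\end{align*}
\end{lemma}
\begin{proof}
Write $s=s_2$. The group $L^\times/L^{\times2}$ has order $2^{n+2s}$, so $\#H_2=2^{2g+2s-2}$ and $\#M^\perp=2^{2g+s-1}$.

Let $I\subseteq H_2$ be the image of $J(\Q_2)/2J(\Q_2)$. Its order is $2^g\,\#J[2](\Q_2)=2^{g+s-1}$. By \cite[\S5]{BG}, the form $B_\alpha$ is split for every $\alpha\in I$; that is, $e_2=1$ on $I$. Lemma \ref{quadlemma} shows that $I$ is isotropic, and so $I=I^\perp$ by comparing orders. The same lemma shows that $e_2$ sums to zero on each non-trivial coset of $I$. Hence $\sum_{\alpha\in H_2}e_2(\alpha)=2^{g+s-1}$, and
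\begin{align*}
\sum_{\alpha\in M^\perp}e_2(\alpha)=\frac{1}{\#M}\sum_{\zeta\in M}\sum_{\alpha\in H_2}e_2(\alpha)\langle\alpha,\zeta\rangle=\frac{1}{\#M}\sum_{\zeta\in M}e_2(\zeta)\sum_{\alpha\in H_2}e_2(\alpha\zeta)=2^{g+s-1}\beta(f).
\end{align*}
Adding $\#M^\perp$ and dividing by $2$ gives the result.
\end{proof}

\subsection{2-descent for \texorpdfstring{$\Z_2$}{Z2}-extensions}

\begin{definition}
A \textit{$2$-adic condition} $\cL$ assigns a subgroup of $H_2$ to each \'etale $\Q_2$-algebra of degree $n$, compatibly with isomorphisms. For $f\in\cF$, we denote by $\Sel_{\cL}(f)$ the group of $\alpha\in H_\Q$ such that:
\begin{itemize}
\item $\alpha$ is positive at every real place of $K_f$;
\item $\alpha\in U_p^+$ for every odd prime $p$;
\item the image of $\alpha$ in $H_2$ lies in $\cL$.
\end{itemize}
\end{definition}

\begin{proposition}\label{descent}
For $f\in\cF_{r_2}$, we have
\begin{align*}
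\dim_{\F_2}\Sel_{M^\perp}(f)\geq r_2+\delta(K_f)-t(f).
\end{align*}
\end{proposition}
\begin{proof}
Write $K=K_f$, and let $A$ be the kernel of the corestriction map
\begin{align*}
\Hom(G_K,\Z_2)\rightarrow\Hom(G_\Q,\Z_2)\simeq\Z_2
\end{align*}
on continuous characters. Since $n$ is a $2$-adic unit, $A$ is a direct summand, and it is free of rank $r_2+\delta(K)$. Reduction modulo $2$ and Kummer theory therefore give an injection of $A/2A$ into $K^\times/K^{\times2}$. Its image lies in $H_\Q$, as corestriction corresponds to the norm.

Let $\alpha$ be the image of $\chi\in A$. The character $\chi$ is trivial on complex conjugations and unramified outside $2$. Hence $\alpha$ is totally positive and lies in $U_p$ for every odd $p$. For $v\mid2$, local class field theory views $\chi$ as a homomorphism $K_v^\times\rightarrow\Z_2$, with $(-1)^{\chi(y)}=(\alpha,y)_{K_v}$. Such a homomorphism kills the roots of unity, so $\alpha\in M^\perp$. Finally, replacing each $U_p$ by $U_p^+$ imposes at most $t(f)$ linear conditions.
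\end{proof}

We also need two conditions adapted to the cyclotomic tower. Let $L_{v,\infty}$ be the cyclotomic $\Z_2$-extension of $L_v$. Define $C'\subseteq C\subseteq H_2$ to be the subgroups of classes that become squares, for every $v$, in $L_{v,\infty}$ and in $L_{v,\infty}L_v^{\mathrm{ur}}$, respectively.

\begin{lemma}\label{cyclemma}
We have $\#C'\leq2^{s_2-1}$ and $\#C\leq4^{s_2-1}$. Moreover, let $f\in\cF'_{r_2}$.
\begin{itemize}
\item[(1)] If $\Sel_{C'}(f)$ is trivial, then $X'(K_f)=0$.
\item[(2)] If $\Sel_{C}(f)$ is trivial, then $X(K_f)=0$.
\end{itemize}
\end{lemma}
\begin{proof}
The Galois groups of $L_{v,\infty}$ and $L_{v,\infty}L_v^{\mathrm{ur}}$ over $L_v$ are topologically generated by one and two elements, respectively. The corresponding subgroups of $L^\times/L^{\times2}$ thus have orders at most $2^{s_2}$ and $4^{s_2}$. The first contains $2$, and the second contains $2$ and $5$. The norm condition therefore has index at least $2$ in the first and at least $4$ in the second, which gives the bounds.

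Write $K=K_f$, and suppose that $X(K)\neq0$. By Nakayama's lemma, $X(K)$ has a quotient $\Z/2\Z$ on which $\mathrm{Gal}(K_\infty/K)$ acts trivially. The corresponding extension of $K_\infty$ has Galois group $\Z_2\times\Z/2\Z$ over $K$. It is therefore $K_\infty(\sqrt\alpha)$ for a class $\alpha\in K^\times/K^{\times2}$ other than $1$ and $2$. This class is totally positive, has even valuation at the odd primes, and becomes a square in each $L_{v,\infty}L_v^{\mathrm{ur}}$. Its norm is consequently $1$ or $2$ modulo squares. After replacing $\alpha$ by $2\alpha$ if necessary, we have $\alpha\in H_\Q$. As $t(f)=0$, this is a non-trivial element of $\Sel_C(f)$, proving (2).

If we start from $X'(K)$ instead, then $\alpha$ becomes a square in each $L_{v,\infty}$, which proves (1).
\end{proof}

\section{Bounds on average}

\subsection{Families defined by congruences}

By Krasner's lemma, the isomorphism class of the pair $(L,f'(\theta)L^{\times2})$ is a locally constant function of a separable polynomial $f\in\cP(\Z_p)$. This pair determines $H_p$, $e_p$ and all the local subgroups defined above.

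\begin{definition}
Fix $r_2$ and a finite set of primes $S$ containing $2$. For each $p\in S$, let $\Omega_p\subseteq\cP(\Z_p)$ be a non-empty compact open set of separable polynomials on which the above pair is constant. For $p\notin S$, let $\Omega_p$ be the set of polynomials that are maximal at $p$. The associated \textit{cell} is
\begin{align*}
\cC\coloneqq\{f\in\cF_{r_2}:f\in\Omega_p\text{ for all }p\}.
\end{align*}
\end{definition}

The quantities $t$, $s_2$ and $\beta$ are constant on a cell. Let $\Omega_\infty(X)\subseteq\cP(\R)$ be the set of separable polynomials of height less than $X$ with $r_2$ pairs of non-real roots. Its volume is a positive constant times $X^D$, where $D\coloneqq n(n+1)/2-1$.

\begin{lemma}\label{celllemma}
\leavevmode
\begin{itemize}
\item[(1)] Maximality at $p$ depends only on $f$ modulo $p^2$. The polynomials in $\cP(\Z_p)$ that are not maximal have measure $\nu_p\leq1/(p^2-1)$.
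\item[(2)] A cell has $(1+o(1))\vol(\Omega_\infty(X))\prod_p\vol(\Omega_p)$ elements of height less than $X$, and the product is positive.
\item[(3)] Outside a set of arbitrarily small upper density, $\cF_{r_2}$ is a finite disjoint union of cells with a common $S$. The same holds for $\cF'_{r_2}$, with $S=\{2\}$.
\end{itemize}
\end{lemma}
\begin{proof}
By Dedekind's criterion, $f$ is not maximal if and only if $f\in(p,\phi)^2$ for some monic $\phi$ that is irreducible modulo $p$. If $\phi$ has degree $d$, this forces $2d\leq n-1$, as $n$ is odd. The ring $\Z_p[x]/(p,\phi)^2$ has order $p^{3d}$ and is spanned by the monomials of degree at most $2d-1\leq n-2$. Each $\phi$ therefore accounts for measure $p^{-3d}$, and $\nu_p\leq\sum_{d\geq1}p^{-2d}$. This proves (1).

We use the tail estimate of Bhargava--Shankar--Wang \cite[\S4]{BSW} in the following form. Order all monic integer polynomials $x^n+a_1x^{n-1}+\cdots+a_n$ by $\max|a_k|^{1/k}$. Then the upper density of those whose discriminant is divisible by $p^2$ for some prime $p>Y$ tends to $0$ as $Y\to\infty$. The same statement follows for $\cP(\Z)$. Indeed, the translates $f(x+a)$, for $f\in\cP(\Z)$ of height less than $X$ and $|a|\leq X$, are distinct, have height $O(X)$, and have the same discriminant as $f$.

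Reducible polynomials have density $0$, and finitely many congruence conditions have the expected density. Part (2) therefore follows from (1) and the tail estimate. For (3), let $S$ be the set of primes up to a large $Y$, or $S=\{2\}$ in the second case. For each $p\in S$, remove from $\cP(\Z_p)$ a compact open neighbourhood of small measure of the discriminant locus, and partition the remainder into finitely many sets $\Omega_p$.
\end{proof}

\subsection{Counting orbits}

Let $\Lambda=\Z^n$, with the bilinear form whose Gram matrix has entries $1$ on the antidiagonal and $0$ elsewhere. Let $G=\mathrm{SO}(\Lambda)$ act by conjugation on the space $V$ of self-adjoint operators of trace $0$, which has dimension $D$. Let $\mathrm{ch}:V\rightarrow\cP$ be the characteristic polynomial. We normalise measures on $V$ by the lattice $V(\Z)$, and use a fixed invariant top form over $\Q$ to define measures on $G$. We require the following results of Bhargava--Gross.

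\begin{theorem}[{\cite[\S\S4, 5, 10]{BG}}]\label{BGthm}
There is a constant $\mathcal{J}\in\Q^\times$ such that the following hold.
\begin{itemize}
\item[(1)] Let $k$ be a field of characteristic $0$ and let $f\in\cP(k)$ be separable. The $G(k)$-orbits on $\mathrm{ch}^{-1}(f)$ correspond bijectively to the $\alpha\in H_k$ with $B_\alpha\simeq B_1$. The orbit attached to $\alpha$ is that of multiplication by $\theta$ on $(L,B_\alpha)$. Its stabiliser is $\{z\in L:z^2=1,\ \Nm z=1\}$.
\item[(2)] For a $G(\Z_p)$-invariant integrable function $\varphi$ on $V(\Q_p)$,
\begin{align*}
\int_{V(\Q_p)}\varphi=|\mathcal{J}|_p\vol(G(\Z_p))\int_{\cP(\Q_p)}\ \sum_{T\in G(\Z_p)\backslash\mathrm{ch}^{-1}(f)}\frac{\varphi(T)}{\#\Stab_{G(\Z_p)}(T)}\,df.
\end{align*}
\item[(3)] For each $p$, let $\varphi_p\geq0$ be a locally constant, compactly supported, $G(\Z_p)$-invariant function on $V(\Q_p)$, equal to the indicator function of $V(\Z_p)$ for almost all $p$. Consider the $G(\Z)$-orbits of those $T\in V(\Q)$ for which $\mathrm{ch}(T)$ is irreducible and lies in $\Omega_\infty(X)$, and whose class is trivial in $H_\R$ but not in $H_\Q$. The sum of $\prod_p\varphi_p(T)$ over these orbits is at most
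\begin{align*}
2^{1-r_1-r_2}\,|\mathcal{J}|\vol(G(\Z)\backslash G(\R))\vol(\Omega_\infty(X))\prod_p\int_{V(\Q_p)}\varphi_p+o(X^D).
\end{align*}
\end{itemize}
\end{theorem}

In \cite{BG}, the height is a power of $\hgt$ and the orbit of $\alpha=1$ is called \textit{distinguished}. Part (3) is their count with congruence weights, for the real distinguished orbit, whose stabiliser has order $2^{r_1+r_2-1}$. Parts (2) and (3) are given there for functions supported on $V(\Z_p)$. The versions above follow on replacing $T$ by $NT$ for a suitable integer $N$. This multiplies heights by $N$ and local volumes by $|N|_v^D$, and these factors cancel by the product formula.

The group $G$ has Tamagawa number $2$. It has class number $1$, since the indefinite unimodular lattice $\Lambda$ is unique in its genus and has the automorphism $-1$ of determinant $-1$. Hence
\begin{align}\label{tamagawa}
G(\Z)\backslash G(\Q)\simeq{\prod_p}'\,G(\Z_p)\backslash G(\Q_p),\qquad \vol(G(\Z)\backslash G(\R))\prod_p\vol(G(\Z_p))=2.
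\end{align}

The next proof follows the weighting argument of \cite{BG}, with our local conditions in place of local solubility.

\begin{proposition}\label{average}
Let $\cC$ be a cell and let $\cL$ be a $2$-adic condition. Then
\begin{align*}
\Avg_\cC\big(\#\Sel_\cL(f)-1\big)\leq2^{2-r_1-r_2-t}\cdot\frac{\#\{\alpha\in\cL:e_2(\alpha)=1\}}{2^{s_2-1}}.
\end{align*}
\end{proposition}
\begin{proof}
Put $\Sigma_p\coloneqq U_p^+$ for odd $p$ and $\Sigma_2\coloneqq\{\alpha\in\cL:e_2(\alpha)=1\}$. If $\alpha\in\Sel_\cL(f)$, then $B_\alpha\simeq B_1$ over $\R$ and over $\Q_p$ for all odd $p$. The product formula for Hasse invariants gives $e_2(\alpha)=1$, and then $B_\alpha\simeq B_1$ over $\Q$ by the Hasse--Minkowski theorem. Thus distinct elements of $\Sel_\cL(f)$ define distinct $G(\Q)$-orbits, whose classes lie in $\Sigma_p$ for every $p$.

We construct weights $\varphi_p$ with two properties. Firstly, whenever $\mathrm{ch}(T)\in\Omega_p$ and the class of $T$ lies in $\Sigma_p$,
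\begin{align}\label{weightsum}
\sum_{h\in G(\Z_p)\backslash G(\Q_p)}\varphi_p(h\cdot T)\geq1.
\end{align}
Secondly,
\begin{align}\label{weightmass}
\int_{V(\Q_p)}\varphi_p=|\mathcal{J}|_p\vol(G(\Z_p))\vol(\Omega_p)\,\frac{\#\Sigma_p}{2^{s_p-1}}.
\end{align}
The last ratio is constant on $\Omega_p$, and it equals $1$ for $p\notin S$.

Suppose that $p\notin S$. Let $\varphi_p$ be the indicator function of $V(\Z_p)\cap\mathrm{ch}^{-1}(\Omega_p)$. For $T$ in this set, $\Lambda\otimes\Z_p$ is free of rank $1$ over the maximal order $R=\Z_p[\theta]$. Its form is unimodular, so it is $B_\alpha$ for a unit $\alpha\in R^\times$ of square norm, unique up to $R^{\times2}$. Every such $\alpha$ occurs, because unimodular $\Z_p$-lattices are classified by rank and determinant. As $\mathrm{O}(\Lambda)=G\times\{\pm1\}$, the $G(\Z_p)$-orbits in $V(\Z_p)$ above $f$ correspond bijectively to $U_p=\Sigma_p$. Each stabiliser has order $2^{s_p-1}$, since $R$ contains the idempotents of $L$. This proves \eqref{weightsum}, and \eqref{weightmass} follows from Theorem \ref{BGthm}(2).

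Suppose that $p\in S$. There is an integer $j$ such that every orbit above $\Omega_p$ with class in $\Sigma_p$ meets $p^{-j}V(\Z_p)$. Indeed, near a given $f$, all square classes are represented by a fixed finite list of polynomials in $\theta$. The corresponding Gram matrices vary continuously, so the split ones are brought to the standard form by matrices in a compact set. The claim then follows from the compactness of $\Omega_p$.

Let $Y_p$ be the compact open set of $T\in p^{-j}V(\Z_p)$ above $\Omega_p$ with class in $\Sigma_p$, and put
\begin{align*}
m(T)\coloneqq\#\{h\in G(\Z_p)\backslash G(\Q_p):h\cdot T\in Y_p\}.
\end{align*}
Above the separable polynomials, the geometric fibres of $\mathrm{ch}$ are single orbits and the stabilisers form a finite \'etale group scheme, so the action of $G$ is proper. Hence $m$ is finite and locally constant on $Y_p$. Let $\varphi_p=1/m$ on $Y_p$, and $\varphi_p=0$ elsewhere. As $m$ is constant on $G(\Q_p)$-orbits, \eqref{weightsum} holds with equality. If $T'$ runs over the $G(\Z_p)$-orbits in $Y_p\cap G(\Q_p)\cdot T$, then
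\begin{align*}
m(T)=\sum_{T'}\frac{2^{s_p-1}}{\#\Stab_{G(\Z_p)}(T')}.
\end{align*}
Each class in $\Sigma_p$ therefore contributes $2^{1-s_p}$ to the inner sum in Theorem \ref{BGthm}(2), which proves \eqref{weightmass}.

For irreducible $f$, the stabilisers in $G(\Q)$ are trivial because $\Nm(-1)=-1$. By \eqref{tamagawa} and \eqref{weightsum}, the $G(\Z)$-orbits inside the rational orbit of a Selmer element have total weight at least $1$. We now apply Theorem \ref{BGthm}(3), replacing $\varphi_p$ for $p>Y$ by the larger indicator function of $V(\Z_p)$. Let $X\to\infty$ and then $Y\to\infty$. Using \eqref{weightmass}, \eqref{tamagawa}, the product formula for $\mathcal{J}$ and Lemma \ref{celllemma}(2), we obtain
\begin{align*}
\Avg_\cC\big(\#\Sel_\cL(f)-1\big)\leq2\cdot2^{1-r_1-r_2}\prod_p\frac{\#\Sigma_p}{2^{s_p-1}}.
\end{align*}
The factors at the odd primes multiply to $2^{-t}$, as required.
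\end{proof}

\subsection{Consequences for the defect and the cyclotomic tower}

\begin{theorem}\label{mainthm}
For every cell $\cC\subseteq\cF_{r_2}$, we have
\begin{align}\label{mainineq}
\Avg_\cC\big(2^{\delta(K_f)}-1\big)\leq2^{t-r_2}+2^{-g}\beta.
\end{align}
Moreover, for $k\geq1$, the set of $f$ with $\delta(K_f)\geq k$ has upper density in $\cF_{r_2}$ at most $(2^{-r_2}\pi^2/8+2^{-g})/(2^k-1)$.
\end{theorem}
\begin{proof}
Since $2g+1=r_1+2r_2$, Proposition \ref{average} and Lemma \ref{gausslemma} give
\begin{align*}
\Avg_\cC\#\Sel_{M^\perp}(f)\leq1+2^{r_2-t}\big(1+2^{-g}\beta\big).
\end{align*}
By Proposition \ref{descent}, we have $2^{\delta(K_f)}\leq2^{t-r_2}\#\Sel_{M^\perp}(f)$, and \eqref{mainineq} follows.

As $\beta\leq1$, the set of $f$ with $\delta(K_f)\geq k$ has upper density at most $(2^{t-r_2}+2^{-g})/(2^k-1)$ in $\cC$. We sum this over the cells of Lemma \ref{celllemma}(3), weighted by their densities. A prime contributes to $t$ only if no polynomial in $\Omega_p$ is maximal. The weighted sum of $2^t$ is therefore at most
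\begin{align*}
\prod_{p\text{ odd}}(1+\nu_p)\leq\prod_{p\text{ odd}}(1-p^{-2})^{-1}=\frac{\pi^2}{8}.
\end{align*}
The complement of the cells has arbitrarily small upper density, which completes the proof.
\end{proof}

\begin{corollary}\label{mostcor}
The set of $f$ with $\delta(K_f)\neq0$ has upper density $O(e^{-cn})$ in $\cF$, for an absolute constant $c>0$.
\end{corollary}
\begin{proof}
The density of $\cF_{r_2}$ in $\cF$ is the probability that $f$ has $r_2$ pairs of non-real roots when the $c_k$ are independent and uniform in $[-1,1]$. By the Erd\H{o}s--Tur\'an inequality \cite{ET}, such a polynomial has $O\big(\sqrt{n\log(n/|c_n|)}\big)$ real roots. Hence there is an absolute $\varepsilon>0$ such that, for large $n$, we have $r_2\geq n/4$ whenever $|c_n|\geq e^{-\varepsilon n}$. By Theorem \ref{mainthm}, the upper density in question is at most $e^{-\varepsilon n}+O(2^{-n/4})$.
\end{proof}

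\begin{theorem}\label{iwasawathm}
In $\cF'_{r_2}$, the set of $f$ with $X'(K_f)\neq0$ has upper density at most $2^{2-r_1-r_2}$, and the set of $f$ with $X(K_f)\neq0$ has upper density at most $(n+1)2^{1-r_1-r_2}$. In particular, Theorem \ref{ThmB} holds.
\end{theorem}
\begin{proof}
On a cell with $S=\{2\}$, Lemma \ref{cyclemma} and Proposition \ref{average} bound the two upper densities by $2^{2-r_1-r_2}$ and $2^{s_2+1-r_1-r_2}$, respectively. By Lemma \ref{celllemma}(3), it remains to show that the mean of $2^{s_2}$ over $\cP(\Z_2)$ is at most $n+1$.

Since $n$ is odd, translation shows that this equals the mean over all monic polynomials of degree $n$ in $\Z_2[x]$. Now $2^{s_2}$ is the number of monic divisors of $f$. The multiplication map on pairs of monic polynomials of degrees $d$ and $n-d$ has $2$-adically integral Jacobian. By change of variables, the mean number of monic divisors of degree $d$ is at most $1$. Summing over $0\leq d\leq n$ gives the bound.

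Finally, suppose that $X'(K_f)=0$. The Gross--Kuz'min conjecture is then immediate. Moreover, $X(K_f)$ is generated by the Frobenius elements at the finitely many primes of $K_\infty$ above $2$, so it is finitely generated over $\Z_2$ and $\mu=0$. For totally real $K_f$, the vanishing of $X(K_f)$ gives Greenberg's conjecture.
\end{proof}

\section{Totally real fields}

When $r_2=0$ and $t=0$, the right-hand side of \eqref{mainineq} is $1+2^{-g}\beta$. To complete the proof of Theorem \ref{ThmA}, we exhibit in every odd degree a congruence class on which $\beta$ is negative. Consider the following condition on $f\in\cP(\Z_2)$:
\begin{align}\label{star}\tag{$\star$}
f(x+a)\equiv x(x-1)(x^{n-2}+2)\pmod{32}\qquad\text{for some }a\in\Z.
\end{align}
It defines a compact open subset of $\cP(\Z_2)$. This subset is non-empty, since $n$ is odd and so the $x^{n-1}$ term can be removed by a translation.

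\subsection{A negative Gauss sum}

\begin{lemma}\label{neglemma}
If $f$ satisfies \eqref{star}, then $f$ is separable and $\beta(f)=-1/2$.
\end{lemma}
\begin{proof}
Translation changes neither $L$ nor $f'(\theta)$, so we may replace $f(x)$ by $f(x+a)$. By Hensel's lemma, $f$ has roots $a_1\equiv0\pmod{16}$ and $a_2\equiv1\pmod{32}$. We have $f'(a_1)\equiv-2\pmod{16}$ and $f'(a_2)\equiv3\pmod{32}$, so these values have square classes $-2$ and $3$.

Write $f=(x-a_1)(x-a_2)h$. Then $h\equiv x^{n-2}\pmod2$, and $h(a_1)$ has valuation $1$. Hence $h$ is an Eisenstein polynomial, $f$ is separable, and
\begin{align*}
L=\Q_2\times\Q_2\times L_3,
\end{align*}
where $L_3$ is a field of odd degree. The only roots of unity of $2$-power order in each factor are $\pm1$. The non-trivial elements of $M$ are therefore
\begin{align*}
\zeta_1=(1,-1,-1),\qquad\zeta_2=(-1,1,-1),\qquad\zeta_1\zeta_2=(-1,-1,1).
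\end{align*}

We have $B_1=[-2]\perp[3]\perp Q$ for a form $Q$ on $L_3$, and $B_1$ has the same Witt class as $[1]$. In the Witt group of $\Q_2$, it follows that
\begin{align*}
B_{\zeta_1}=[-2,-2]-B_1=[-2,-2,-1],\qquad B_{\zeta_2}=[3,3]-B_1=[3,3,-1].
\end{align*}
Both ternary forms are anisotropic, since neither $-2$ nor $3$ is a sum of two squares in $\Q_2$. Hence $e_2(\zeta_1)=e_2(\zeta_2)=-1$. Finally,
\begin{align*}
\langle\zeta_1,\zeta_2\rangle=(-1,-1)_{L_3}=(-1)^{n-2}=-1,
\end{align*}
so $e_2(\zeta_1\zeta_2)=-1$ by Lemma \ref{quadlemma}. We conclude that $\beta(f)=(1-3)/4$.
\end{proof}

\begin{remark}
For $f=x(x-1)(x+2)$, the sign can be checked without Lemma \ref{gausslemma}. The group $M^\perp$ consists of the $16$ classes $(bc,b,c)$ with $b=2^i5^j$ and $c=2^k5^l$. The associated form $[-2bc,3b,6c]$ is split exactly when
\begin{align*}
(6c,3b)_{\Q_2}=(-1)^{i+j+k+jk+il}
\end{align*}
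equals $1$. This happens for $6$ of the $16$ classes, in agreement with Lemmas \ref{gausslemma} and \ref{neglemma}.
\end{remark}

\subsection{A positive proportion in every signature}

\begin{theorem}\label{realthm}
Let $0\leq r_2\leq g$, and let $\cF^\star_{r_2}$ be the set of $f\in\cF'_{r_2}$ that satisfy \eqref{star}. Then $\cF^\star_{r_2}$ has positive density in $\cF_{r_2}$, and Leopoldt's conjecture at $2$ holds for $K_f$ for a set of $f$ whose lower density in $\cF^\star_{r_2}$ is at least
\begin{align*}
1-2^{-r_2}+2^{-g-1}>0.
\end{align*}
In particular, the $2$-adic zeta function of $K_f$ has a simple pole at $s=1$ for a positive proportion of $f\in\cF_0$.
\end{theorem}
\begin{proof}
By Lemma \ref{neglemma} and compactness, $\cF^\star_{r_2}$ is a finite disjoint union of cells with $S=\{2\}$, on each of which $t=0$ and $\beta=-1/2$. It has positive density by Lemma \ref{celllemma}(2). On each of these cells, \eqref{mainineq} shows that the set of $f$ with $\delta(K_f)\neq0$ has upper density at most $2^{-r_2}-2^{-g-1}$.

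For the last assertion, Colmez's formula \cite{Col} expresses the residue at $s=1$ as a non-zero multiple of the $2$-adic regulator of $K_f$, and this regulator is non-zero exactly when $\delta(K_f)=0$.
\end{proof}

\end{document}
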